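# The Bounds of Noisy Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sender–receiver games in which the sender transmits one long message, each letter of which is subject to exogenous noise. Preferences are arbitrary, nobody can commit, and both players have unlimited computing power. For every finite channel, we determine the outcomes of approximate equilibria as the message length grows. There are only three possibilities: the babbling outcomes, the cheap-talk outcomes, or all outcomes that a mediator can implement. The last case holds exactly when two non-redundant letters can be confused. Thus, an arbitrarily small probability of typos replaces the mediator. When letters from a rich alphabet can be lost, exact equilibria approximate every strict communication equilibrium and, for generic games with transparent motives, the sender's optimal mediation value. The proofs rest on a code that lets the sender run a lottery whose draw she cannot see or influence and whose alternatives the receiver cannot learn.

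JEL codes: C72, D82, D83

Keywords: Sender–receiver games; communication equilibrium; noisy channels; value of mediation

## 1 Introduction

A mediator helps an informed party and a decision maker by garbling what the first tells the second. A platform can pass on a seller's claims only some of the time, and a trade association can blur a member's report before it reaches a regulator. The garbling works because it follows a rule that was designed for the problem at hand and that nobody can alter. Ordinary communication is garbled too, since words are lost, mistyped, and misheard. But these errors are not designed by anyone, and a careful speaker can almost eliminate them by repeating herself.

This paper asks how much of mediation can be achieved with errors of the second kind. Corrao and Dai (2026) interpret a mediator as a *designed* noisy channel and, for senders with transparent motives, characterize when such a channel improves on cheap talk. We take the channel as given and allow arbitrary preferences. The sender observes the state and transmits a word of length $n$. Each letter is independently distorted by a fixed channel, and the receiver then acts. There is no feedback, correlation device, or third party.

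Call a channel *noisy* if, after discarding letters that merely act as mixtures of others, two distinct letters can produce the same output. Our first result is that every noisy channel can *emulate* every communication mechanism. There is a code under which the receiver obtains the mechanism's output and almost nothing else. Moreover, any word the sender might transmit has almost the same effect as some random report to the mechanism.

Our second result classifies all finite channels. As $n$ grows, the outcomes of approximate equilibria converge to the communication equilibrium outcomes if the channel is noisy. Otherwise they converge to the cheap-talk outcomes, or to babbling if the channel transmits nothing. The amount and the form of the noise are irrelevant, and no channel delivers an intermediate set.

Our third result concerns exact equilibria. Suppose each letter of a rich alphabet is lost with a fixed probability $\delta\in(0,1)$. Then exact equilibria approximate every strict communication equilibrium. Under transparent motives, they generically approximate the sender's optimal mediation value. The sender's value therefore jumps from the quasiconcave envelope of Lipnowski and Ravid (2020) at $\delta=0$ to the mediation value of Corrao and Dai (2026) at every $\delta\in(0,1)$.

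The key idea is a gap between two kinds of rare events. When a bit is sent with heavy repetition, close calls are far more frequent than actual errors. The sender can therefore conceal a deliberate toss-up among the accidental close calls of a message that is otherwise decoded correctly.

**Literature review.** Communication equilibria were introduced by Myerson (1982) and Forges (1986). Myerson (1991) shows by example that an unreliable messenger can help. Blume, Board, and Kawamura (2007) show that, in the uniform-quadratic model of Crawford and Sobel (1982), a suitably chosen level of noise attains the optimal mediated payoff found by Goltsman et al. (2009). These results match the noise to a particular game, whereas ours hold for every noisy channel and every game. Hernández and von Stengel (2014) study equilibria over noisy channels when interests are aligned.

Other work replaces the mediator using additional resources. These include a tailored correlation device (Forges, 1985; Vida and Forges, 2013), additional players (Forges, 1990; Kuwahara, 2026), a special device used interactively (Vida and Āzacis, 2013), and computational limits (Urbano and Vila, 2002). With two players and no noise, even unbounded conversation falls short of mediation (Aumann and Hart, 2003; Arieli, Geffner, and Tennenholtz, 2023).

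The closest technical work is in cryptography. With interaction, noisy channels permit general secure computation (Crépeau and Kilian, 1988; Crépeau, Morozov, and Wolf, 2004), and our definition of a noisy channel comes from that literature. Garg et al. (2015) introduce the one-way problem. Agrawal et al. (2020) solve it for a specially structured finite channel. Agrawal et al. (2021) solve it for the binary erasure and binary symmetric channels, assuming ideal obfuscation and a computationally bounded receiver. We treat every noisy channel and make no computational assumption. Section 6 explains how this bears on the negative results of Garg et al. (2015).

Our proofs borrow several tools: secret sharing (Shamir, 1979; Benaloh and Leichter, 1988), soft covering (Wyner, 1975), recursive majority (Ben-Or and Linial, 1985), randomized matrix products (Kilian, 1988), and proofs built from simulated multiparty computation (Ishai et al., 2007). The idea of letting erasures choose which parts of a proof are inspected is from Garg et al. (2015). To our knowledge, the concealed toss-up, the classification, and the exact-equilibrium results are new.

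**Outline of the paper.** Section 2 illustrates the construction and Section 3 presents the model. Section 4 states the emulation theorem, and Section 5 compares noisy talk with cheap talk and mediation. Sections 6 and 7 contain discussion and applications. The proofs are in the Appendix.

## 2 Illustration: Disclosure without a Platform

Consider the platform example of Corrao and Dai (2026). The state is $0$ or $1$, and the prior on state $1$ is $1/6$. The receiver's optimal action is $L$ at posteriors below $1/3$, $M$ between $1/3$ and $2/3$, and $H$ above $2/3$. The sender gets $2$, $3$, and $1$ from these actions, whatever the state. Her best cheap-talk payoff is $2$.

A mediator gives her $9/4$. After report $0$, it recommends $M$ with probability $1/4$ and $L$ otherwise. After report $1$, it recommends $M$ with probability $5/8$ and $H$ otherwise. The sender cannot run these lotteries herself, since she would always pick $M$. She needs the channel to make the draw, without showing the receiver which lottery was used.

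Suppose each letter is lost with probability $\delta$. Write recommendations as bit strings, added modulo two, and suppose the sender wants a lottery between $M^0$ and $M^1$. She divides her word into blocks, with $N$ blocks carrying each nonzero string $\gamma$ as a public label. She splits $M^0$ into random summands, one per block. A block with label $\gamma$ and summand $g$ consists of many copies of $g$ and of $g+\gamma$, in random order. The receiver takes the majority letter of each block and adds these up.

In an *ordinary* block, $g$ leads by $c$ standard deviations of the noise. In one *special* block, chosen secretly among those with label $M^0+M^1$, the two letters are almost balanced. If no ordinary block is misread, the receiver's sum is $M^0$ or $M^1$, depending on which letters of the special block are lost. A slight imbalance in that block sets the odds.

We need $N$ small enough that no ordinary block is misread, yet large enough that the special block goes unnoticed. To see that both are possible, use the normal approximation with a fair draw, and let $\phi$ and $\Phi$ be the standard normal density and distribution function. An ordinary block is misread with probability

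$$\Phi(-c)\le \frac{e^{-c^2/2}}{c\sqrt{2\pi}}.$$

The margin between the two letters has density $\phi(z)$ in the special block. In an ordinary block, where the receiver does not know which letter is $g$, it has density $\phi(z)e^{-c^2/2}\cosh(cz)$. The second moment of the likelihood ratio is therefore

$$e^{c^2/2}\int\frac{\phi(z)}{\cosh(cz)}\,dz\le \sqrt{\frac{\pi}{2}}\;\frac{e^{c^2/2}}{c}.$$

Take $N\approx e^{c^2/2}$. The expected number of misread blocks is $O(1/c)$. The likelihood ratio for the presence of a special block is an average of $N$ independent terms, so its variance is also $O(1/c)$. For large $c$, the receiver learns the recommendation that was drawn and essentially nothing about the alternative. Lemma 3 makes this calculation rigorous.

Two difficulties remain. The sender must be prevented from rigging the special block, although the receiver cannot locate it. In addition, general channels produce errors that are invisible to the receiver. The general construction handles both.

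## 3 The Model

The sender (she) observes a state $\omega$ in a finite set $\Omega$, drawn from a full-support prior $p$. The receiver (he) chooses an action in a finite set $A$. Payoffs are $u_S,u_R:\Omega\times A\to[0,1]$, extended linearly to lotteries and beliefs. An *outcome* is a distribution $\pi\in\Delta(\Omega\times A)$ with marginal $p$, and $\pi^\omega$ is its conditional distribution given $\omega$. All distances between distributions are in total variation.

An outcome is a *communication equilibrium (CE) outcome* if it satisfies:

- **Obedience:** $\sum_\omega\pi(\omega,a)\,[u_R(\omega,a)-u_R(\omega,a')]\ge0$ for all $a,a'$.
- **Honesty:** $u_S(\omega,\pi^\omega)\ge u_S(\omega,\pi^{\omega'})$ for all $\omega,\omega'$.

A *cheap-talk outcome* is the outcome of a Bayes-Nash equilibrium (BNE) with one noiseless message from some finite set. In a *babbling outcome*, the action is independent of the state and optimal at the prior.

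**Noisy talk.** A *channel* is a map $W:X\to\Delta(Y)$ between finite sets. We call $W(\cdot\mid x)$ the *row* of letter $x$. In the game $G_n(W)$, the sender chooses a word $x\in X^n$. The receiver observes $y\in Y^n$, drawn with probability $\prod_tW(y_t\mid x_t)$, and acts.

An *$\varepsilon$-equilibrium* is a strategy profile at which no type of the sender can gain more than $\varepsilon$, and the receiver cannot gain more than $\varepsilon$ in expectation. Let $\mathcal E(W)$ be the set of outcomes $\pi$ such that, for every $\varepsilon>0$, some $G_n(W)$ has an $\varepsilon$-equilibrium with outcome within $\varepsilon$ of $\pi$. Since extra letters can be ignored, the same then holds for all larger $n$.

**Definition 1.** A row is *extreme* if it is an extreme point of the convex hull of the rows. The channel is *useless* if all rows are equal. It is *noisy* if two distinct extreme rows have intersecting supports. Otherwise it is *clean*.

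A binary symmetric channel with error probability in $(0,1/2)$ is noisy. So is the *erasure channel* on an alphabet with at least two letters, which replaces each letter by the symbol $*$ with probability $\delta\in(0,1)$.

## 4 Emulating a Mediator

A *mechanism* is a map $V:I\to\Delta(O)$ from a finite set of reports to lotteries over a finite set of signals. A *code* of length $n$ consists of an encoder $I\to\Delta(X^n)$ and a decoder $Y^n\to\Delta(O)$.

**Definition 2.** A code for $V$ has *error* $\varepsilon$ if it satisfies:

- **Fidelity:** There is a kernel $K:O\to\Delta(Y^n)$ such that, when any report $i$ is encoded, the joint law of the decoded signal $o$ and the output $y$ is within $\varepsilon$ of $V(o\mid i)K(y\mid o)$.
- **Soundness:** For every word $x\in X^n$, the law of $o$ is within $\varepsilon$ of $\operatorname{co}\{V(\cdot\mid i):i\in I\}$.

Fidelity says that the signal has the right distribution and that the rest of the output is uninformative, because $K$ does not depend on $i$. Soundness covers all words, including those the encoder never uses. Neither property refers to preferences or to the prior.

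**Theorem 1.** *Let $W$ be noisy. For every mechanism $V$ and every $\varepsilon>0$, there is a code for $V$ over $W$ with error $\varepsilon$.*

**Intuition for Theorem 1.** The code has three layers.

The first converts $W$ into an erasure channel with an arbitrarily large alphabet. A random code operating exactly at its decoding threshold delivers its message half the time and otherwise hides it. The sender can shift these odds. Combining many copies through recursive majority ensures that any material shift is statistically visible.

The second layer is the construction of Section 2. A sequence of concealed binary draws moves a token to position $o$ with probability $V(o\mid i)$, and random relabeling hides the token's path.

The third layer certifies that the sender's word is one the second layer could have produced. Pieces of the certificate are placed in boxes that rarely survive transmission. Two boxes from the same group can expose a false certificate, but it takes three to reveal anything else. With many groups, the first event is likely and the second is not.

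## 5 Comparison of communication protocols

### 5.1 Approximate equilibria

**Theorem 2.** *For every game and every channel $W$:*

1. *If $W$ is noisy, $\mathcal E(W)$ is the set of CE outcomes.*
2. *If $W$ is clean, $\mathcal E(W)$ is the set of cheap-talk outcomes.*
3. *If $W$ is useless, $\mathcal E(W)$ is the set of babbling outcomes.*

Part 2 shows that the gain in part 1 is not an artifact of approximate optimization, since vanishing slack adds nothing when the channel is clean. Together with the example of Section 2, it also shows that Theorem 1 holds *only* for noisy channels.

### 5.2 Exact equilibria

Fix $\delta\in(0,1)$. Let $\mathcal X_\delta$ be the closure of the set of outcomes of *exact* BNE over erasure channels with loss probability $\delta$, allowing any finite alphabet and any length. A rich alphabet is the analogue of the usual rich message space.

A CE outcome is *strict* if each recommended action is the unique best reply to its recommendation, and each type $\omega$ strictly prefers $\pi^\omega$ to every $\pi^{\omega'}\ne\pi^\omega$. The sender has *transparent motives* if $u_S$ does not depend on $\omega$. Let $\mathcal V_{MD}(p)$ be her highest expected payoff in a CE outcome.

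**Theorem 3.** *For every $\delta\in(0,1)$:*

1. *Every strict CE outcome belongs to $\mathcal X_\delta$.*
2. *Suppose the sender has transparent motives, and every action that is optimal at some belief is uniquely optimal at some belief. For every prior $p$ outside a finite union of hyperplanes, the sender's highest payoff in $\mathcal X_\delta$ is $\mathcal V_{MD}(p)$.*

**Intuition for Theorem 3.** The code is symmetric, so all the words that encode a given report yield exactly the same payoff. Other words either induce the same play or risk exposure, and the expected loss from exposure exceeds any gain.

Under transparent motives, the sender must also be exactly indifferent *across* reports. We add rare signals at which the receiver is nearly indifferent between two actions. A fixed-point argument then adjusts his behavior at those signals until all reports pay the same.

## 6 Discussion and interpretation of the model

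**The order of limits.** For a fixed alphabet and length, equilibria converge to noiseless equilibria as the noise vanishes. For fixed noise, Theorem 2 gives all mediated outcomes as the length grows. Predictions that separate cheap talk from mediation therefore rely on messages being either perfectly reliable or limited in complexity.

**Negative results in cryptography.** In *random oblivious transfer*, the receiver obtains exactly one of two messages and the sender does not know which. Garg et al. (2015) give negative results for this task over the binary erasure and binary symmetric channels, and Agrawal et al. (2021) describe it as information-theoretically impossible. Theorem 1 covers this task. The impossibility therefore cannot hold for codes whose errors, *including decoding errors*, are only required to vanish. Any statement of it at that level of generality is contradicted by our construction.

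The natural obstruction is monotonicity. If a decoder never returns a wrong message, whatever can be decoded from some letters can be decoded from more. By the Harris–Kleitman inequality, the events of learning the two messages are then nonnegatively correlated. Our decoder does return wrong messages on rare loss patterns. The receiver could find the other message by discarding letters of the special block, but doing so in other blocks yields equally plausible false messages. Our errors vanish slowly, which is consistent with the lower bounds on error in Agrawal et al. (2020, 2021).

**What remains open.** Our codes are extremely long, and we do not determine the length needed for a given accuracy. We also obtain exact equilibria only for erasures with a rich alphabet. Whether Theorem 3 extends to channels under which every output has positive probability is open.

## 7 Applications

**Transparent motives.** By Theorem 2, the sender's highest payoff in $\mathcal E(W)$ is $\mathcal V_{MD}(p)$ for every noisy $W$. The results of Corrao and Dai (2026) thus become results about unmediated talk. Under their full-dimensionality condition, noise benefits the sender if and only if cheap talk is directionally improvable (their Theorem 3). Noise delivers the Bayesian persuasion value only when noiseless talk already does (their Theorem 2).

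**Continuous states and actions.** The construction extends to compact metric spaces $\Omega$ and $A$ with continuous payoffs. Given a CE, partition both spaces into finitely many small cells. Take the state cells of positive probability as reports and representatives of the action cells as signals, and let $V$ be the induced conditional distribution. Types in null cells choose their best report. By uniform continuity, Honesty and Obedience hold up to an error that vanishes with the cell size. Applying Theorem 1 as in the proof of Theorem 2 gives approximate equilibria whose outcomes converge weakly to the CE outcome.

In particular, in the Crawford–Sobel model with any prior and any bias, binary messages with an arbitrarily small rate of typos approach the welfare of optimal mediation.

## A Appendix

### A.1 Preliminaries

A channel is itself a mechanism, so codes can be composed.

**Lemma 1.** *Suppose there is a code for $V$ over a channel $U$ with length $n$ and error $\varepsilon$, and a code for $U$ over $W$ with error $\varepsilon'$. Then there is a code for $V$ over $W$ with error $\varepsilon+n\varepsilon'$.*

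**Proof.** Encode each letter of the outer word independently with the inner code, and decode in the reverse order. Up to error $n\varepsilon'$, the decoded letters are drawn from $U^n$, and the outputs are drawn from them by the inner kernel. Composing the two kernels gives Fidelity. Given any transmitted word, the decoded letters are independent, and each has a law within $\varepsilon'$ of a mixture of rows of $U$. Their joint law is thus within $n\varepsilon'$ of a mixture of rows of $U^n$, which gives Soundness. ∎

### A.2 From noise to erasures

**Lemma 2.** *Let $W$ be noisy. For every finite alphabet $\Sigma$ and every $\varepsilon>0$, there is a code over $W$ with error $\varepsilon$ for the erasure channel on $\Sigma$ with loss probability $1/2$.*

**Proof.** **Step 1: Normalization.** The output law of any word is a mixture of the output laws of words whose letters have extreme rows. We may therefore assume that the rows are the distinct vertices of a polytope.

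Pick an output $y$ that has positive probability at two vertices. Some edge has $W(y\mid\cdot)>0$ at both endpoints. Indeed, if this linear function has several maximizing vertices, two of them are adjacent. If not, some vertex with a positive value is not a maximizer, and it has a neighbor with a larger value.

Let $x_0,x_1$ be the endpoints. Since an edge is a face, there is a function $\varphi_0:Y\to\mathbb R$ with mean $0$ under $x_0$ and $x_1$ and mean at least $1$ under every other letter. Choose $\psi:Y\to\mathbb R$ with mean $-1$ under $x_0$ and mean $1$ under $x_1$.

Replace $W$ by two uses of $W$. Name the letters $0=(x_0,x_1)$ and $1=(x_1,x_0)$, and call all other letters *foreign*. The function

$$\varphi(y,y')=1+\psi(y)\psi(y')+\|\psi\|_\infty^2\,[\varphi_0(y)+\varphi_0(y')]$$

has mean $0$ under $0$ and $1$, and mean at least $1$ under every foreign letter. The rows $r_0,r_1$ of $0$ and $1$ are distinct, have intersecting supports, and are exchanged by a permutation of the outputs.

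Let $q=(r_0+r_1)/2$. Set $\iota(b,y)=\log(r_b(y)/q(y))$ if $r_b(y)>0$, and $\iota(b,y)=-\infty$ otherwise. By symmetry, the mean $C$ and variance $v$ of $\iota(b,\cdot)$ under $r_b$ do not depend on $b$. Distinctness gives $C>0$, and intersecting supports give $C<\log 2$. Also $v>0$: otherwise $r_0=r_1=e^Cq$ on the common support, which forces $C=0$.

Under $r_{1-b}$, the mean of $\iota(b,\cdot)$ is $C$ minus a positive Kullback–Leibler divergence. Truncating from below therefore gives a finite function $\iota'$ with $\iota\le\iota'\le\log2$, equal to $\iota$ on the support of $r_b$, whose mean under $r_{1-b}$ is less than $C$. For words, $\iota$ and $\iota'$ denote sums over positions, and $r_c$ and $q$ denote product measures.

**Step 2: A code with Fidelity.** Let $F\supseteq\Sigma$ be a finite field with at least four elements. For each message in $F$, draw $N=\lceil e^{nC-n^{1/4}}\rceil$ codewords independently and uniformly from $\{0,1\}^n$. The encoder sends a uniformly chosen codeword of its message.

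A codeword is *isolated* if no other codeword is within Hamming distance $3n^{2/3}$. A codeword $c$ *passes* if $\iota(c,y)>nC$. The decoder returns the message of the first isolated codeword that passes, and returns $*$ if there is none.

For each $y$, a uniform $c$ satisfies $\mathbb E\,e^{\iota(c,y)}\le1$, so it passes with probability at most $e^{-nC}$. Averaging over codebooks, the following hold as $n\to\infty$:

- With probability $1-o(1)$, no codeword other than the transmitted one passes.
- With probability $1-o(1)$, the transmitted codeword is isolated, because $C<\log2$.
- By the central limit theorem, the transmitted codeword passes with probability $1/2+o(1)$. Its score lies in $(nC-2n^{1/4},nC]$ with probability $o(1)$.

Hence, when message $s$ is sent, the decoder returns $s$ or $*$, each with probability $1/2+o(1)$. The law of $y$ restricted to the event $\{o=*\}$ is within $o(1)$ of

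$$\nu_s(y)=\frac1N\sum_{c\text{ for }s}r_c(y)\,\mathbf 1\{\iota(c,y)\le nC-2n^{1/4}\}.$$

The expectation $\bar\nu$ of $\nu_s$ over codebooks does not depend on $s$. Moreover,

$$\operatorname{Var}\nu_s(y)\le N^{-1}e^{nC-2n^{1/4}}q(y)^2\le e^{-n^{1/4}}q(y)^2,$$

so $\mathbb E\sum_y|\nu_s(y)-\bar\nu(y)|\to0$. By Markov's inequality, with probability tending to one the codebook has Fidelity error $o(1)$ for the erasure channel on $F$. Here $K(\cdot\mid *)$ is proportional to $\bar\nu$, and $K(\cdot\mid s)$ is the law of $y$ when $s$ is sent and decoded.

**Step 3: Detecting bias.** For any word $x$, let $j(x)$ be its number of foreign letters and let $\beta(x)=\Pr_x(o\ne *)-1/2$. Put $\kappa=\max\{1,v^{-1/2}\}$. We claim that, with probability tending to one over the codebook,

$$\beta(x)\le\kappa\, j(x)/\sqrt n+o(1)\quad\text{uniformly in }x. \tag{1}$$

We may assume $j(x)\le\sqrt n$. Call $c$ *near* $x$ if $x_t=1-c_t$ at fewer than $n^{2/3}$ positions, and *far* otherwise.

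For a near $c$, the sum $\iota'(c,y)$ has mean at most $nC+j(x)$ and variance $nv(1+o(1))$. By the Berry–Esseen theorem, $c$ passes with probability at most $1/2+\kappa j(x)/\sqrt n+o(1)$. Two near codewords are within distance $3n^{2/3}$ of each other, so at most one of them is isolated.

For a far $c$, the mean of $\iota'(c,y)$ falls short of $nC$ by at least a constant times $n^{2/3}$. By Hoeffding's inequality, $c$ passes with probability at most $n^{-2}$ for large $n$. Let $S_x$ be the sum of these probabilities over all far codewords. As a function of the codebook, $S_x$ is a sum of independent terms in $[0,n^{-2}]$ with total mean at most $|F|Ne^{-nC}$. Thus, for large $n$,

$$\mathbb E\,e^{n^2S_x}\le\exp\big((e-1)n^2|F|Ne^{-nC}\big)\le2,$$

and $\Pr(S_x>n^{-1/2})\le2e^{-n^{3/2}}$. A union bound over the exponentially many words $x$ proves (1).

Fix codebooks that satisfy Step 2 and (1), and define

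$$T=\tfrac12-\mathbf 1\{o\ne *\}+\frac{2\kappa}{\sqrt n}\sum_t\varphi(y_t).$$

The variance of $T$ is bounded uniformly in $n$ and $x$. By (1),

$$\mathbb E_xT\ge-\beta(x)+2\kappa j(x)/\sqrt n\ge|\beta(x)|-o(1). \tag{2}$$

When any message is encoded as prescribed, $T$ has mean $o(1)$ and a bounded second moment.

**Step 4: Soundness.** Take a ternary tree of depth $h$ and place the letter to be sent at the root. A node with value $s$ gives its children the values $s+\xi_1\rho$, $s+\xi_2\rho$, and $s+\xi_3\rho$. Here the $\xi$'s are fixed, distinct, nonzero elements of $F$, and $\rho\in F$ is uniform and independent across nodes. Send each leaf's value with the code of Step 2.

A leaf is *recovered* if its decoder does not return $*$. Any other node is recovered if at least two of its children are, and its value is then computed from the first two. By induction, over an ideal erasure channel, the law of the letters received below an unrecovered node does not depend on that node's value.

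Let $Z=2^{-h}\sum_{\ell}T_\ell$, summing over leaves, and let $g(Z)=\min\{1,Z^+/\varepsilon\}$. With probability $g(Z)$, the decoder tosses a fair coin between $*$ and a fixed letter. Otherwise it returns $*$ if the root is unrecovered and the root's value if it is recovered. A value outside $\Sigma$ is replaced by the fixed letter.

Given any transmitted word, the leaves are independent, so $Z$ has standard deviation $O((3/4)^{h/2})$. The majority of three independent signs with means $b_1,b_2,b_3$ has mean $(b_1+b_2+b_3-b_1b_2b_3)/2$. This function is odd and nondecreasing on $[-1,1]^3$, so its absolute value is at most $(|b_1|+|b_2|+|b_3|)/2$. Let $\beta_{\rm root}$ be the probability of recovering the root, minus $1/2$. For fixed $h$, (2) gives

$$|\beta_{\rm root}|\le2^{-h}\sum_\ell|\beta_\ell|\le\mathbb EZ+o(1).$$

Since $g$ is $(1/\varepsilon)$-Lipschitz,

$$\big|\Pr(o\ne *)-\tfrac12\big|\le(1-g(\mathbb EZ))\,|\beta_{\rm root}|+O\big((3/4)^{h/2}/\varepsilon\big)\le\varepsilon+o(1)+O\big((3/4)^{h/2}/\varepsilon\big).$$

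The left side is exactly the distance from the law of $o$ to the convex hull of the erasure channel's rows.

Under the prescribed encoding, $\mathbb E|Z|\le O((3/4)^{h/2})+o(1)$, so the coin is rarely tossed. Fidelity then follows from Step 2 and the property of unrecovered nodes. Taking $h$ and then $n$ large gives error $2\varepsilon$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### A.3 Concealed lotteries

From now on, each letter arrives independently with probability $\lambda=1-\delta\in(0,1)$. Let $V:I\to\Delta(O)$ have positive entries, with $O=\{1,\dots,m\}$ and $m\ge2$. Let $\Gamma$ be the set of $m\times m$ matrices over $\mathbb F_2$. A *symmetry* of $\Gamma^n$ permutes the positions and applies a bijection of $\Gamma$ at each position. Symmetries also act on outputs, and they commute with the erasure channel.

**Lemma 3.** *For every $\varepsilon>0$, there is a code for $V$ over the erasure channel on $\Gamma$ with the following properties, where $L_i$ is the support of the encoder at report $i$.*

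- *(a) Fidelity holds with error $\varepsilon$.*
- *(b) For every $z\in L_i$ and every set $B$ of positions,*
$$\sum_{o}\Big|\Pr\nolimits_z(o\text{ is decoded and all of }B\text{ is lost})-\delta^{|B|}V(o\mid i)\Big|\le\varepsilon.$$
- *(c) There is a group $\mathcal G$ of symmetries such that each $L_i$ is an orbit of $\mathcal G$, the encoder is uniform on $L_i$, and the decoder is $\mathcal G$-invariant.*

**Proof.** **Step 1: A sequence of binary draws.** For $j=1,\dots,m-1$, let $\tau_j$ be the permutation matrix that swaps $j$ and $j+1$, and put

$$\theta_{ij}=V(o>j\mid i)\,/\,V(o\ge j\mid i)\in(0,1).$$

Let $\chi_j\in\{0,1\}$ be independent with means $\theta_{ij}$, and let $e_1,\dots,e_m$ be the unit vectors. Then $\tau_{m-1}^{\chi_{m-1}}\cdots\tau_1^{\chi_1}e_1=e_o$, where $o$ has law $V(\cdot\mid i)$.

Draw independent uniform permutation matrices $R_1,\dots,R_{m-2}$, and let $R_{m-1}$ be the identity. For $\chi\in\{0,1\}$, define

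$$M_1^\chi=R_1\tau_1^\chi e_1e_1^\top,\qquad M_j^\chi=R_j\tau_j^\chi R_{j-1}^{-1}\quad(j\ge2).$$

Note that $M_j^0\ne M_j^1$. Write $\sigma_j=M_j^{\chi_j}$. Given $(\chi_j)_j$, the matrices $\sigma_2,\dots,\sigma_{m-1}$ are independent uniform permutation matrices, and $\sigma_1=(\sigma_{m-1}\cdots\sigma_2)^{-1}e_oe_1^\top$. So the law of $(\sigma_j)_j$ given $o$ does not depend on $i$.

**Step 2: The code.** We use three parameters: $r$ is chosen large, then $c$ large given $r$, then $k$ large given both. Let $N=\lceil e^{c^2/2}\rceil$ and $s=\sqrt{2k\lambda\delta}$. For $\mu\in\mathbb R$, let $d(\mu)$ be an integer nearest to $\mu s/(2\lambda)$.

A *block* with label $\gamma\ne0$, anchor $g\in\Gamma$, and tilt $\mu$ is a uniformly random arrangement of $k+d(\mu)$ copies of $g$ and $k-d(\mu)$ copies of $g+\gamma$.

The word has $m-1$ stages. Stage $j$ has $N$ blocks for each nonzero $\gamma\in\Gamma$, at fixed locations. Its anchors are uniform subject to summing to $M_j^0$. One block, chosen uniformly among those with label $M_j^0+M_j^1$, is *special* and has tilt $-\Phi^{-1}(\theta_{ij})$. All other blocks are *ordinary* and have tilt $c$.

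The decoder takes the most frequent received letter in each block and sums these within stage $j$ to obtain $\hat\sigma_j$. It returns the $o$ satisfying $\hat\sigma_{m-1}\cdots\hat\sigma_1e_1=e_o$. If there is no such $o$, or if some block is tied or empty, it returns $1$.

**Step 3: Proof of (b).** Let $n_+$ and $n_-$ count the received copies of $g$ and $g+\gamma$ in a block. They are independent binomial variables, and $D=(n_+-n_-)/s$ converges in law to $\mathcal N(\mu,1)$ as $k\to\infty$. Say the block *flips* if $D<0$.

In the limit, ties have probability zero, and the special block of stage $j$ flips with probability $\theta_{ij}$. Let $\chi_j$ indicate this flip. Since $N\Phi(-c)\le1/c$ for large $c$, the limiting probability that some ordinary block flips is at most $m|\Gamma|/c$. Absent ties and ordinary flips, $\hat\sigma_j=M_j^{\chi_j}$. By Step 1, this proves (b) for $B=\emptyset$.

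If $\delta^{|B|}\le\varepsilon/2$, then (b) is trivial. Otherwise $|B|$ is bounded in terms of $\varepsilon$ and $\delta$. Conditioning on the loss of $B$ then changes each $D$ by $O(k^{-1/2})$, which does not affect the limits.

**Step 4: Proof of (a).** A block's *winner* is $g+\gamma$ if the block flips and $g$ otherwise. Its *shape* records, for each position, whether the letter is lost, equals the winner, or equals the other letter. The output is a function of the shapes and winners.

Shapes and flips are independent of the anchors. Hence, given the $R_j$, the shapes, and the flips, the winners in stage $j$ are uniform subject to their sum. That sum is $M_j^{\chi_j}$ unless an ordinary block flips.

Let $P$ be the law of an ordinary block's shape. For $\chi\in\{0,1\}$, let $Q^\chi$ be the sub-probability law of a special block's shape on the event that its flip indicator is $\chi$ and

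$$1/r\le|D|\le r,\qquad|n_++n_--2k\lambda|\le r\sqrt k. \tag{3}$$

For large $r$ and $k$, condition (3) fails with arbitrarily small probability.

Given $(n_+,n_-)$, the arrangement of received and lost letters is uniform, whatever the tilt. By the de Moivre–Laplace local limit theorem, uniformly on (3), the probability of $(n_+,n_-)$ under tilt $\mu$ is asymptotic to $\phi(D-\mu)$ times a factor that is independent of $\mu$ and symmetric in the two counts. Compare the special block with an ordinary block that has the same shape and does not flip. For large $k$, this gives

$$\frac{Q^\chi}{P}\le\sup_{1/r\le z\le r}\frac{2\phi(0)}{\phi(z-c)}\le\Lambda:=2\exp\Big(\frac{c^2}{2}-\frac cr+\frac{r^2}2\Big).$$

Now place one draw from $Q^\chi$ at a uniform location among $N-1$ draws from $P$. The density of the resulting measure with respect to $P^N$ is an average of $N$ independent copies of $Q^\chi/P$. Its mean is the total mass of $Q^\chi$, and its variance is at most

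$$\Lambda/N\le2e^{-c/r+r^2/2},$$

which tends to zero as $c\to\infty$.

Therefore, given the $R_j$, the shapes and the $\chi_j$ are arbitrarily close in law to independent variables, with every shape distributed as $P$ and $\chi_j$ having mean $\theta_{ij}$. Up to a small error, the output is thus generated as follows. Draw $(\sigma_j)_j$ as in Step 1, draw winners uniformly subject to these sums, and draw independent shapes from $P$. In this experiment, the law of the output given $o$ does not depend on $i$. By Step 3, the decoder returns this $o$ with probability close to one. This proves (a).

**Step 5: Proof of (c).** Let $\mathcal G$ be generated by the following operations:

1. Permute the positions within a block.
2. Permute the blocks that have a common stage and label.
3. Add a matrix to all letters of each block, with the added matrices summing to zero within each stage.
4. For $j\le m-2$ and a permutation matrix $R$, multiply the letters of stage $j$ on the left by $R$ and those of stage $j+1$ on the right by $R^{-1}$. Move the blocks so that their labels are transformed in the same way.

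Each operation preserves the encoder's law and the decoder; the fourth replaces $R_j$ by $RR_j$. Given two words in $L_i$, operation 4 matches their $R_j$, operation 2 their special locations, operation 3 their anchors, and operation 1 their arrangements. So $L_i$ is an orbit, and an invariant law on an orbit is uniform. ∎

### A.4 Certificates

Fix a code from Lemma 3, which we call the *base code*. Let $n$ be its length and let $L=\bigcup_iL_i\subseteq\Gamma^n$.

For $w=(u,z)\in\mathbb F_2^L\times\Gamma^n$, let $Q(w)$ be the vector that lists the products $u_{z'}u_{z''}$ for $z'\ne z''$, the number $1+\sum_{z'}u_{z'}$, and the entries of $z+\sum_{z'}u_{z'}z'$. This is a polynomial map of degree two. It vanishes exactly when $z\in L$ and $u$ is the indicator of $z$.

**Boxes.** To certify $z\in L$, take the corresponding $w$ and perform $T$ independent *rounds*. In each round, write $w=\sum_Pw_P$ as a uniformly random sum of ten *shares*, indexed by the two-element subsets $P$ of $\{1,\dots,5\}$.

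For $b=1,\dots,5$, *box* $b$ contains the shares $w_P$ with $b\notin P$. Any two shares lie together in some box. We can therefore fix an identity

$$Q\Big(\sum_Pw_P\Big)=\sum_bQ_b,$$

where $Q_b$ depends only on the shares in box $b$. Box $b$ also contains vectors $f_{bb'}$ for $b'\ne b$. These are drawn uniformly subject to

$$f_{bb'}=f_{b'b},\qquad\sum_{b'\ne b}f_{bb'}=Q_b. \tag{4}$$

On a connected graph, such a system over $\mathbb F_2$ is solvable exactly when its right-hand sides sum to zero, as they do here.

Each box is split into $\ell$ uniformly random summands, sent as $\ell$ letters. It is *opened* if all of them arrive, which has probability $\eta=\lambda^\ell$. Otherwise the summands that arrive are independent uniform noise. We set $T=\lceil\eta^{-5/2}\rceil$, so that $T\eta^2\to\infty$ and $T\eta^3\to0$ as $\eta\to0$.

**Packets.** Position $t$ of the base word is sent as a single letter, called *packet* $t$. It consists of $z_t$ and, for each round, a decomposition of $z_t$ into ten summands. The prescribed summands are the $t$-th entries of the $z$-parts of the shares.

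Any sufficiently large alphabet can carry this word. At each position, fix a surjection from the alphabet onto the admissible contents, with a designated preimage for each content. Every word $x$ then specifies boxes, packets, and a string $z(x)\in\Gamma^n$. The *base output* consists of the letters $z_t$ in the packets that arrive, with $*$ at the other positions.

**Tests.** There are three kinds of tests.

- A *box test* checks the sum in (4).
- A *pair test* checks that two boxes of one round agree on their common shares and on $f_{bb'}$.
- A *link test* checks that a box and a packet agree on their common entries.

The receiver runs every test involving only opened boxes and received packets. A round *leaks* if at least three of its boxes are opened. Some round leaks with probability $\zeta\le10T\eta^3$, independently of the word and of packet losses.

Given a word and the set of opened boxes, let $B$ be the set of packets, received or not, that fail a link test with an opened box. The receiver's tests all succeed exactly when the opened boxes pass their box and pair tests and all of $B$ is lost.

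**Lemma 4.**

- *(a) A certified word passes every test. Conditional on no leak, the output is generated from the base output by a kernel that does not depend on $z$. If a round leaks, its opened boxes determine $z$.*
- *(b) For every $\varepsilon>0$, the following holds if $\eta$ is small enough. For every word $x$ there is $z'\in L$ such that, with probability at least $1-\varepsilon$, no round leaks and either the opened boxes fail a box or pair test, or $B\supseteq\{t:z(x)_t\ne z'_t\}$.*

**Proof.** (a) The first claim holds by construction, and the last holds because any three boxes contain all ten shares.

Two boxes $b,b'$ contain all shares except $w_{\{b,b'\}}$. These nine shares are uniform and independent of $w$. Together with $z_t$, they determine this round's part of packet $t$. The vectors $f$ in the two boxes are uniform subject to the equations (4) that involve only those boxes. This is because each such assignment extends in the same number of ways to the triangle formed by the other three boxes. So the two boxes and the received packets can be generated from the base output. The same holds with fewer boxes, and rounds are independent given $z$.

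(b) Call a round *coherent* if its five boxes pass all box and pair tests. The shares of a coherent round define some $w$, and summing (4) gives $Q(w)=0$. A coherent round thus defines a word of $L$.

Suppose at least half the rounds are incoherent. Each of them produces a failed test with probability at least $\eta^2$. So no box or pair test fails with probability at most $(1-\eta^2)^{T/2}$, and any $z'$ will do.

Otherwise, at least $T/(2|L|)$ coherent rounds define the same $z'\in L$. If $z(x)_t\ne z'_t$, packet $t$ fails a link test with some box in each of these rounds. The probability that some such $t$ is missing from $B$ is at most $n(1-\eta)^{T/(2|L|)}$.

Both bounds, and $\zeta$, tend to zero with $\eta$. ∎

### A.5 Proofs of the theorems

**Proof of Theorem 1.** The case $|O|=1$ is trivial. By perturbing $V$ slightly, we may assume that its entries are positive.

First consider an erasure channel with $\delta=1/2$ and a large alphabet. The encoder draws $z$ from the base code and certifies it. If a test fails, the decoder draws $o$ from $V(\cdot\mid i_0)$ for a fixed report $i_0$. Otherwise it applies the base decoder to the base output. Fidelity holds with error $\varepsilon+\zeta$ by Lemmas 3(a) and 4(a).

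For Soundness, fix a word $x$, take $z'\in L_i$ from Lemma 4(b), and condition on a set of opened boxes in the event described there. If the boxes fail a test, $o$ has law $V(\cdot\mid i_0)$. If not, the tests succeed exactly when $B$ is lost, and in that case the base output is the same as if $z'$ had been sent. By Lemma 3(b), the law of $o$ is then within $\varepsilon$ of

$$\delta^{|B|}V(\cdot\mid i)+(1-\delta^{|B|})V(\cdot\mid i_0).$$

Averaging over the opened boxes gives Soundness with error $2\varepsilon$.

This code has a finite length and a finite alphabet. Lemmas 1 and 2 transfer it to $W$ with an arbitrarily small additional error. ∎

**Proof of Theorem 2.** **Part 1.** In an $\varepsilon$-equilibrium, each type can imitate any other, and the receiver can replace his action by any function of it. So Honesty and Obedience hold up to $\varepsilon$, and every element of $\mathcal E(W)$ is a CE outcome.

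Conversely, let $\pi$ be a CE outcome. Apply Theorem 1 with $I=\Omega$, $O=A$, and $V(\cdot\mid\omega)=\pi^\omega$. Let the sender encode the state and the receiver play the decoded action. The outcome is within $\varepsilon$ of $\pi$.

Type $\omega$ gets at least $u_S(\omega,\pi^\omega)-\varepsilon$. By Soundness and Honesty, no word gives her more than $u_S(\omega,\pi^\omega)+\varepsilon$. By Fidelity, any strategy of the receiver pays within $\varepsilon$ of its composition with $K$. That composition is a response to the recommendations of $\pi$, so by Obedience it pays at most $\mathbb E_\pi u_R$. The receiver's own strategy pays at least $\mathbb E_\pi u_R-\varepsilon$. The profile is therefore a $2\varepsilon$-equilibrium.

**Part 2.** Choose one letter for each extreme row, and call the words over these letters *extreme*. The output identifies an extreme word, and every other word is equivalent to a mixture of extreme words. Any cheap-talk equilibrium is reproduced exactly by assigning extreme words to messages and reading unassigned words as a fixed message.

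Conversely, let $\pi\in\mathcal E(W)$ and $U_\omega=u_S(\omega,\pi^\omega)$. In each approximating equilibrium, replace the sender's words by equivalent mixtures of extreme words. Each extreme word induces a posterior $\mu$ and a lottery $\rho$ over actions. This gives a distribution on the compact set $\Delta(\Omega)\times\Delta(A)$. Take a weak limit point of these distributions.

The receiver's expected regret vanishes along the sequence, as does each type's gain from any word. So the limit is concentrated on the compact set of pairs $(\mu,\rho)$ such that $\rho$ is a best reply to $\mu$ and $u_S(\omega,\rho)\le U_\omega$ for all $\omega$. The mean of $\mu\otimes\rho$ under the limit is $\pi$. By Carathéodory's theorem, finitely many such pairs also have mean $\pi$. Use them as messages. Type $\omega$ averages $U_\omega$ and no message gives her more, so this is a cheap-talk equilibrium.

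**Part 3.** The output is independent of the state, so every limit outcome is babbling. Every babbling outcome is an exact equilibrium outcome. ∎

For Theorem 3, fix a base code with error $\varepsilon$ and a lottery $\alpha\in\Delta(A)$. The sender *reports* $i$ by drawing $z$ uniformly from $L_i$ and certifying it. An *invariant strategy* of the receiver is a pair of $\mathcal G$-invariant maps $(\rho_0,\rho_1)$ into $\Delta(A)$, used as follows:

- If a test fails, he plays $\alpha$.
- If no test fails and no round leaks, he applies $\rho_0$ to the base output.
- Otherwise he applies $\rho_1$ to the string $z$ read from the first leaking round.

Suppose the sender chooses reports according to $M:\Omega\to\Delta(I)$. By Lemma 4(a), the receiver's posterior is determined by the base output when no round leaks and by $z$ when one does. By Lemma 3(c), these posteriors are $\mathcal G$-invariant. Failed tests have probability zero. So the receiver has an exact best reply that is invariant. Against an invariant strategy, all certified words for a given report induce the same lottery.

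We also use a consequence of Fidelity. Let $(\rho_0,\rho_1)$ be a best reply to $M$, and let $\tilde\rho:O\to\Delta(A)$ be the composition of $K$ and $\rho_0$. Then:

> **(★)** For each $i$, the joint law of $o$ and the action drawn from $\rho_0$ is within $\varepsilon$ of $V(o\mid i)\tilde\rho(a\mid o)$. Moreover, $\tilde\rho$ is a $2\varepsilon$-best reply to $M$ in the game with mechanism $V$.

The second claim holds because the receiver could have applied any strategy for that game to the decoded signal. By invariance, the first claim also holds conditional on each $z\in L_i$.

**Lemma 5.** *Let $\kappa>0$ and $\varepsilon\le\varepsilon_0:=\lambda\kappa/20$. The following holds if $\eta$ is small enough given the base code. Take an invariant strategy and a map $\hat a:O\to A$ such that, for every $z\in L$, $\rho_0$ plays $\hat a(o)$ with probability at least $1-\varepsilon_0$. Let $U_i$ be the payoff of type $\omega$ from report $i$, and let $U^*=\max_iU_i$. If $u_S(\omega,\alpha)\le U^*-\kappa$, then no word gives type $\omega$ more than $U^*$.*

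**Proof.** Take $\zeta\le\varepsilon_0$. Applying Lemma 3(b) to a set $B$ and to $\emptyset$ shows that, for $z'\in L_i$,

$$\Big|\mathbb E_{z'}\big[u_S(\omega,\rho_0)\,\mathbf 1\{B\text{ is lost}\}\big]-\delta^{|B|}U_i\Big|\le2(\varepsilon+\varepsilon_0)+\zeta\le\lambda\kappa/4.$$

Fix a word $x$ and condition on a set of opened boxes with no leak. Suppose that either the boxes fail a box or pair test, or $B$ is nonempty and $z(x)$ agrees with some $z'\in L$ outside $B$. Then $\alpha$ is played with probability at least $\lambda$, and the bound above gives

$$\text{conditional payoff}\le U^*-3\lambda\kappa/4. \tag{5}$$

*Case 1: $z(x)\notin L$.* By Lemma 4(b), (5) applies with probability at least $1-\varepsilon_0$. So $x$ pays less than $U^*$.

*Case 2: $z(x)\in L_i$.* Call a round *defective* if any of its box, pair, or link tests fails in $x$, and let $d$ be the number of defective rounds. Define two events that depend only on which boxes are opened:

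- $E$: the opened boxes fail a box or pair test, or $B\ne\emptyset$.
- $E'$: a defective round leaks, or $E$ occurs and some round leaks.

Each defective round independently triggers $E$ with probability at least $\eta^2$. Hence $\Pr(E)\ge\frac12\min\{1,d\eta^2\}$. Also, $E$ is independent of the rounds that are not defective. Since $d\le T$,

$$\Pr(E')\le10d\eta^3+10T\eta^3\Pr(E)\le30\max\{\eta,T\eta^3\}\Pr(E). \tag{6}$$

Compare $x$ with a certified word for $z(x)$, under the same losses. Outside $E\cup E'$, they induce the same play, because three boxes of a non-defective round read $z(x)$. On $E\setminus E'$, (5) applies to $x$, while the certified word has conditional payoff at least $U_i-\zeta$. On $E'$, the gain is at most $1$. So the payoff of $x$ exceeds $U_i$ by at most

$$(U^*-U_i)-\frac{\lambda\kappa}{2}\big(\Pr(E)-\Pr(E')\big)+\Pr(E').$$

By (6), this is at most $U^*-U_i$ when $\eta$ is small. ∎

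**Proof of Theorem 3.** **Part 1.** Let $\pi$ be strict. If all types receive the same lottery, $\pi$ is babbling and there is nothing to prove.

Otherwise, let $I$ index the distinct lotteries, let $O$ be the set of recommended actions, and let $\alpha$ be the uniform average of the lotteries. Mixing each lottery with a small weight on $\alpha$ preserves strictness. We may thus assume that the resulting mechanism $V$ has positive entries. Every type strictly prefers her own lottery to $\alpha$.

Let each type send her own report, and let the receiver play an invariant best reply. By (★) and strict Obedience, $\rho_0$ plays $o$ with probability $1-O(\varepsilon)$ under every $z\in L$. The induced lotteries therefore converge to those of $V$ as $\varepsilon,\eta\to0$. For small $\varepsilon$ and $\eta$, each type strictly prefers her own report to the others, and prefers it to $\alpha$ by a margin $\kappa$ that does not depend on $\varepsilon$ or $\eta$. Lemma 5 rules out all other words. The profile is an exact BNE with outcome arbitrarily close to $\pi$.

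**Part 2.** Every BNE outcome is a CE outcome, so $\mathcal V_{MD}(p)$ is an upper bound. Delete the actions that are never optimal, and write $v_a=u_S(a)$. Let $C_a\subseteq\mathbb R^\Omega_+$ be the cone of unnormalized beliefs at which $a$ is optimal. By assumption, each $C_a$ has nonempty interior, on which $a$ is uniquely optimal.

Writing $x_a=\pi(\cdot,a)$, the CE outcomes with sender payoff $s$ are the solutions of

$$x_a\in C_a,\qquad\sum_ax_a=p,\qquad\sum_a(v_a-s)x_a=0. \tag{7}$$

This is the zero-covariance condition of Corrao and Dai (2026).

Assume that $p$ lies in no proper subspace spanned by extreme rays of the cones $C_a$. This excludes finitely many hyperplanes. Then $p\in\operatorname{int}C_{a_0}$ for some $a_0$. Let $v_0=v_{a_0}$. If $\mathcal V_{MD}(p)=v_0$, babbling suffices. Otherwise fix $s\in(v_0,\mathcal V_{MD}(p))$. We construct exact equilibria with payoff arbitrarily close to $s$.

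*Step 1: Slack.* We claim that $(p,0)$ is an interior point of the convex cone

$$\mathcal K=\Big\{\Big(\sum_ax_a,\ \sum_a(v_a-s)x_a\Big):x_a\in C_a\text{ for all }a\Big\}.$$

It belongs to $\mathcal K$, by mixing babbling with an optimal CE outcome. If it is not interior, there is $(f,g)\ne0$ such that $\langle f,p\rangle=0$ and $\langle f+(v_a-s)g,\cdot\rangle\ge0$ on $C_a$ for every $a$. For a CE outcome $(x_a)$ with payoff $s'$, this gives

$$0\le\sum_a\langle f+(v_a-s)g,\,x_a\rangle=(s'-s)\langle g,p\rangle.$$

Taking $s'=v_0$ and $s'=\mathcal V_{MD}(p)$ shows that $\langle g,p\rangle=0$. So every term of the sum vanishes, for every CE outcome.

For babbling, the nonnegative functional $f+(v_0-s)g$ vanishes at the interior point $p$ of $C_{a_0}$, so it is zero. Hence $g\ne0$, and $(v_a-v_0)\langle g,\cdot\rangle\ge0$ on $C_a$. In an optimal CE outcome, each $x_a$ with $v_a\ne v_0$ therefore lies in the face $C_a\cap g^\perp$. By (7),

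$$(\mathcal V_{MD}(p)-v_0)\,p=\sum_a(v_a-v_0)x_a.$$

So $p$ is spanned by extreme rays lying in $g^\perp$, a contradiction.

A linear map sends the interior of a convex set onto the relative interior of its image. Thus every point near $(p,0)$ is generated by vectors $x_a\in\operatorname{int}C_a$.

*Step 2: Tuning signals.* The $v_a$ are not all equal. A generic segment between two cones with different sender payoffs therefore crosses a facet shared by some $C_{a^+}$ and $C_{a^-}$ with $v_{a^+}>v_{a^-}$. At a generic point of this facet, no third action is optimal. Otherwise three payoff vectors of the receiver would be collinear, and the middle one would never be uniquely optimal.

Let $h=u_R(\cdot,a^+)-u_R(\cdot,a^-)$ and $J=|\Omega|-1$. Choose a basis $\nu_1,\dots,\nu_J$ of $h^\perp$ consisting of strictly positive vectors at which exactly $a^+$ and $a^-$ are optimal. By our assumption on the prior, $p\notin h^\perp$.

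Put $\kappa=(s-v_0)/2$ and $\bar v=(v_{a^+}+v_{a^-})/2$. Scale the $\nu_j$ down so that $\sum_j\nu_j(\omega)/p(\omega)<\varepsilon_0/2$ for all $\omega$, with $\varepsilon_0$ as in Lemma 5. Scaling them further if needed, Step 1 provides $x_a\in\operatorname{int}C_a$ with

$$\sum_ax_a+\sum_j\nu_j=p,\qquad\sum_a(v_a-s)x_a+(\bar v-s)\sum_j\nu_j=0.$$

Let $I=\Omega$ and $O=A\sqcup\{1,\dots,J\}$. Define $V_0(a\mid\omega)=x_a(\omega)/p(\omega)$ and $V_0(j\mid\omega)=\nu_j(\omega)/p(\omega)$. Suppose the receiver obeys each signal $a$ and mixes equally between $a^+$ and $a^-$ at each signal $j$. Then every report to $V_0$ pays $s$.

Choose a stochastic matrix $M_0$ with positive entries, close to the identity, and let $V=M_0^{-1}V_0$. Then $V$ is a mechanism with positive entries. Every report to $V$ pays $s$ against the same behavior, and produces one of the signals $j$ with probability less than $\varepsilon_0/2$.

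The columns $b_j=V(j\mid\cdot)$ and the constant vector $\mathbf 1$ form a basis of $\mathbb R^I$. Indeed, $M_0$ maps them to $\nu_j/p$ and $p/p$, where division is by coordinates.

Pick $\omega_0$ with $h(\omega_0)\ne0$. For $t\in\mathbb R^J$, obtain $M_t$ from $M_0$ by adding to row $\omega_0$ the vector $d$ defined by

$$\langle d,\mathbf 1\rangle=0,\qquad\langle d,b_j\rangle=\frac{t_j}{p(\omega_0)h(\omega_0)}.$$

Under the reporting strategy $M_t$, the unnormalized belief at signal $j$ has inner product $t_j$ with $h$. Fix $\bar t>0$ so small that the following hold throughout the cube $[-\bar t,\bar t]^J$:

- $M_t$ has positive entries.
- Action $a$ is uniquely optimal at signal $a$.
- Only $a^+$ and $a^-$ can be optimal at each signal $j$.

*Step 3: Exact indifference.* Use the certified code for $V$, with $\alpha=a_0$. For an invariant best reply to $M_t$, write the vector of payoffs from the different reports as

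$$U=\xi_0\mathbf 1+\sum_j\xi_jb_j.$$

By (★), uniformly over $t$ and over best replies, as $\varepsilon,\eta\to0$ we have

$$\xi_0=s+o(1),\qquad\xi_j=(v_{a^+}-v_{a^-})\big(\tilde\rho(a^+\mid j)-\tfrac12\big)+o(1).$$

Moreover, $\tilde\rho(a^+\mid j)$ tends to $1$ if $t_j=\bar t$ and to $0$ if $t_j=-\bar t$. So, for small $\varepsilon$ and $\eta$, we have $\xi_j>0$ on the first of these faces of the cube and $\xi_j<0$ on the second.

Let $\Xi(t)$ be the set of vectors $(\xi_1,\dots,\xi_J)$ generated by invariant best replies to $M_t$. It is nonempty and convex, and $\Xi$ is bounded with a closed graph. Let $\Pi$ be the projection onto the cube. Apply Kakutani's theorem to the correspondence

$$(t,\xi)\mapsto\{\Pi(t-\xi)\}\times\Xi(t).$$

The sign conditions exclude fixed points with $t$ on the boundary of the cube. Hence there is a $t$ with $0\in\Xi(t)$.

At this $t$ and the corresponding best reply, every report pays exactly $\xi_0$, so $M_t$ is optimal among reporting strategies. Set $\hat a(a)=a$ and $\hat a(j)=a^+$. By (★), for small $\varepsilon$ and every $z\in L$, $\rho_0$ plays $\hat a(o)$ with probability at least $1-\varepsilon_0$. Also $v_0\le\xi_0-\kappa$ for small $\varepsilon$ and $\eta$. Lemma 5 then rules out all other words.

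The profile is therefore an exact BNE with sender payoff $s+o(1)$. Letting $s\uparrow\mathcal V_{MD}(p)$ completes the proof. ∎
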